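\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\size}{size}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\title{A uniform Thue--Siegel theorem for values of $G$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $G$-functions that are linearly independent over the field of
algebraic functions, and their values at algebraic points of bounded degree
close to the origin. We bound the number of points at which these values satisfy
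a linear relation with coefficients in a given finite-dimensional space $V$ of
complex or $p$-adic numbers. The bound is effective, is the same at every place,
and depends on $V$ only through its dimension. As an application, we bound the
number of exceptions to the period conjecture in bounded degree among the
integral members of a symplectic pencil that is smooth at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Siegel~\cite{Sie}, Galochkin~\cite{Gal}, Bombieri~\cite{Bom}
and the Chudnovskys~\cite{CC}, it has been known that independent $G$-functions
take independent values at algebraic points that are sufficiently close to the
origin. In the simplest case, if $f$ is a transcendental $G$-function and $K$ is
a number field, then $f(1/n)\notin K$ for all large integers~$n$.

These theorems concern relations with algebraic coefficients. The relations that
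occur in geometry usually have transcendental ones. For instance, the periods of
a family of varieties are combinations of $G$-functions whose coefficients are
the periods of one fiber, and a series of Ramanujan type relates values of
$G$-functions to a power of~$\pi$. Baldi, Binyamini and Urbanik~\cite{BBU}
recently showed that such constants can be eliminated by considering several
exceptional points at once. They place these points on a curve in a power of the
base, as did D\`ebes and Zannier~\cite{DZ}, and apply Bombieri's theorem to that
curve. They conclude that the exceptional integers have density zero.

In this paper, we bound the number of exceptional points, uniformly in the
transcendental constants. Let $v$ be a place of $\Q$, let $\C_v$ be $\C$ or
$\C_p$ with its usual absolute value $|\cdot|$, and choose any embedding
$\Qbar\subset\C_v$. Let $h$ be the absolute logarithmic Weil height. For
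$0<\kappa\le1$, we say that $t\in\Qbar^\times$ is \emph{$\kappa$-small} if
\[
  |t|\le e^{-\kappa h(t)}
\]
and the series under consideration converge at $t$. The basic examples, with
$\kappa=1$, are $t=1/n$ in $\C$ and $t=p^n$ in $\C_p$.

\begin{thm}\label{thm:main}
Let $g=(g_1,\dots,g_\nu)$ be $G$-functions that are linearly independent over
$\overline{\Q(x)}$. There is an effective constant $c$, depending only on $g$,
with the following property. Let $v$ be a place of $\Q$, let $d,u\ge1$ and
$0<\kappa\le1$, and let $\theta_1,\dots,\theta_u\in\C_v$. Then at most
\[
  \exp\bigl((2d/\kappa)^{c^u}\bigr)
\]
$\kappa$-small points $t$ satisfy a nontrivial relation
\[
  \beta_1g_1(t)+\dots+\beta_\nu g_\nu(t)=0,\qquad
  \beta_j\in K\theta_1+\dots+K\theta_u,
\]
where $K$ is a number field of degree at most $d$ containing $t$.
\end{thm}

Here $K$ and the $\beta_j$ may vary with $t$, and nothing is assumed about
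the~$\theta_i$. As in the theorems of Thue, Siegel and Roth, the proof does not
bound the heights of the exceptional points.

We begin, as in~\cite{BBU}, by eliminating the $\theta_i$ between $u$ exceptional
points. This gives a relation with algebraic coefficients between values at
several points. Earlier results on such relations concern points that are tied
together, such as $1/n$ and $-1/n$~\cite{Hat}, or fixed multiples of one very
small number~\cite{DHK}. Our points are arbitrary, so we give each of them its
own variable. Three difficulties follow.
\begin{enumerate}
\item An auxiliary function must vanish at the origin to an order much larger
than its degree, in all variables simultaneously.
\item Roth's lemma~\cite{Rot} requires rapidly increasing heights, whereas a
uniform count must also cover points of comparable height.
\item The relation has arbitrarily large height, and the differential module
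that it defines depends on it.
\end{enumerate}

For the first, we extend the relation to a horizontal section of the dual system
and work in the graded algebra generated by its coordinates. This is a variant
of the graded Pad\'e approximations of~\cite{CC}. The relation gives a
hyperplane section of this algebra (Section~\ref{sec:G}), and in large degree
this section accounts for only a small fraction of the dimension.

For the second, we prove in Section~\ref{sec:zero} a form of Roth's lemma with
no condition on the ratios of the heights. Its conclusion resembles the
arithmetic part of Faltings' product theorem~\cite{Fal}, and its proof uses only
resultants.

The third is handled in Section~\ref{sec:several}. We select the degree in the
graded algebra by the pigeonhole principle, and then let the degrees in the
other variables tend to infinity, so that the relation affects only error terms.
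We deduce Theorem~\ref{thm:main} in Section~\ref{sec:count}. In
Section~\ref{sec:examples} we apply it to spans of values, to series of
Ramanujan type, and to periods.

\section{$G$-functions and the dual system}\label{sec:G}

In this section, we attach a differential system to $g$ and study the solutions
of its dual. Throughout, $c,c_1,c_2\ge1$ denote effective constants that depend
only on $g$, and $c$ may change from line to line.

For a finite family $\mathcal A$ in a number field $K$, we put
\[
  h(\mathcal A)=\sum_w\frac{[K_w:\Q_w]}{[K:\Q]}
  \log\max\bigl(1,\max_{a\in\mathcal A}|a|_w\bigr).
\]
If $[K:\Q]\le D$, then every nonzero $a\in\mathcal A$ satisfies Liouville's
inequality
\begin{equation}\label{eq:liouville}
  -D\,h(\mathcal A)\le\log|a|\le D\,h(\mathcal A).
\end{equation}
We write $\|P\|$ for the sum of the archimedean absolute values of the
coefficients of a polynomial $P$.

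\subsection{One variable}

Recall that a \emph{$G$-function} is a series $\sum a_nx^n\in\Qbar[[x]]$ that
satisfies a linear differential equation over $\Qbar(x)$, and such that the
conjugates of $a_n$ and the common denominator of $a_0,\dots,a_n$ grow at most
geometrically.

Let $k$ be a number field containing the coefficients of the $g_j$. The
derivatives of all orders of the $g_j$ span a $k(x)$-vector space of finite
dimension $\mu$. Choose a basis $y_1,\dots,y_\mu$ among them, with $y_j=g_j$ for
$j\le\nu$. We order it so that $y_1,\dots,y_\lambda$ is a basis of its span over
$\overline{\Q(x)}$, where $\nu\le\lambda\le\mu$. The column vector $y$ satisfies
\[
  y'=Ay,\qquad y_j=\sum_{i\le\lambda}b_{ji}\,y_i,
\]
where $A$ has entries in $k(x)$, the $b_{ji}$ are algebraic functions, and
$(b_{ji})_{i,j\le\lambda}$ is the identity matrix. Fix a nonzero $T\in\Z[x]$ such
that $TA$ has entries in $\cO_k[x]$ and each $Tb_{ji}$ is integral over
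$\Qbar[x]$. Effectivity is understood in terms of these data and of the growth
constants of~$y$.

Define $A_0=1$ and $A_{s+1}=A_s'+A_sA$. The only deep result on $G$-functions
that we use is the following theorem of the Chudnovskys~\cite{CC}; see
also~\cite[Chap.~VI]{And} and~\cite[Chap.~VIII]{DGS}.

\begin{thm}\label{thm:chud}
If $y'=Ay$, and the entries of $y$ are $G$-functions that are linearly
independent over $k(x)$, then there are positive integers $q_n\le c^n$ such that
$q_nT^sA_s/s!$ has entries in $\cO_k[x]$ for all $s\le n$.
\end{thm}

For $t\in\Qbar$ with $T(t)\ne0$, consider the matrix of power series
\[
  Z_t(z)=\sum_{s\ge0}A_s(t+z)\frac{(-z)^s}{s!}.
\]
The recurrence for $A_s$ gives
\begin{equation}\label{eq:dual}
  Z_t(0)=1,\qquad Z_t'=-Z_t\,A(t+z).
\end{equation}

\begin{lem}\label{lem:height}
If $h(t)\ge1$, then the coefficients of $z^0,\dots,z^n$ in the entries of $Z_t$
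form a family of height at most $c_1n\,h(t)$.
\end{lem}

\begin{proof}
Let $\ell\ge1$ bound the degrees of $T$ and $TA$. The polynomial matrices
$U_s=T^sA_s/s!$ satisfy
\[
  (s+1)U_{s+1}=TU_s'-sT'U_s+U_s\,TA.
\]
Hence $\deg U_s\le\ell s$, and $\|U_s\|\le c^s$ in every complex embedding. We
have
\[
  Z_t=\sum_s U_s(t+z)\,T(t+z)^{-s}(-z)^s.
\]
Put $\rho_w=\max(1,|t|_w)^\ell\max(1,|T(t)|_w^{-1})$. Let $w$ be finite and
$s\le n$. The coefficients of $U_s(t+z)$ are bounded at $w$ by
$|q_n|_w^{-1}\max(1,|t|_w)^{\ell s}$. By the binomial series, the coefficient of
$z^a$ in $T(t+z)^{-s}$ is bounded by $|T(t)|_w^{-s}\rho_w^a$. The coefficients in
the statement are therefore bounded by $|q_n|_w^{-1}\rho_w^n$. At an archimedean
place, the same expansion gives the bound $c^n\rho_w^n$. Summing over $w$, we
find a height of at most $\log q_n+n\bigl(\log c+\ell h(t)+h(T(t))\bigr)$.
\end{proof}

\subsection{Several variables}\label{sub:several}

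From now on $x=(x_1,\dots,x_m)$. Let $K\supset k$ be a number field, let
$t\in K^m$ satisfy $T(t_l)\ne0$ for all $l$, and put $z=x-t$. For
$J=(j_1,\dots,j_m)\in\{1,\dots,\mu\}^m$, let
\[
  y_J=y_{j_1}(x_1)\cdots y_{j_m}(x_m)\in K[[x]].
\]
Let $e=(e_J)$ be a nonzero row vector over $K$ that is supported on
$\{1,\dots,\nu\}^m$. We define
\[
  Z=Z_{t_1}(z_1)\otimes\dots\otimes Z_{t_m}(z_m),\qquad
  \varepsilon=(\varepsilon_J)=eZ.
\]
Thus $\varepsilon_J\in K[[z]]$ has constant term $e_J$. Note that the $y_J$ are
expanded at the origin, and the $\varepsilon_J$ at~$t$.

\begin{lem}\label{lem:rank}
Let $\varphi_1,\dots,\varphi_{n'}\in K[[z]]$ be linearly independent over $K(x)$.
Suppose that
\[
  Q\,\varepsilon_J\varphi_s=\sum_{p=1}^nQ_{Jsp}f_p\qquad\text{for all }J,s,
\]
where $f_p\in K[[z]]$, $Q,Q_{Jsp}\in K[x]$ and $Q\ne0$. Then the $n'\times n$
matrix $\Phi$ with entries $\Phi_{sp}=\sum_JQ_{Jsp}\,y_J\in K[[x]]$ has
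rank~$n'$.
\end{lem}

\begin{proof}
Let $\cK_0$ and $\cK_t$ be algebraic closures of the fraction fields of
$\Qbar[[x]]$ and $K[[z]]$. Let $\Omega$ and $\Omega_l$ be the algebraic closures
of $K(x)$ and $K(x_l)$ in $\cK_0$.

We first check that the $y_I$ with $I\in\{1,\dots,\lambda\}^m$ are linearly
independent over $\Omega$. Let $\mathcal F_l\subset\cK_0$ be the algebraic closure
of the field generated by $x_l$ and the power series in the other variables.
Series in $x_l$ and series in the other variables are linearly disjoint over
$\Qbar$. Hence $\Omega_l(y_1(x_l),\dots,y_\lambda(x_l))$ and $\mathcal F_l$ are free
over $\Omega_l$. As $\Omega_l$ is algebraically closed, they are linearly
disjoint over it~\cite[Chap.~VIII, \S4]{Lan}. So
$y_1(x_l),\dots,y_\lambda(x_l)$ are linearly independent over $\mathcal F_l$.
Applying this for $l=1,\dots,m$ in turn proves the claim.

Next we show that $\xi=\sum_Jy_J\otimes\varepsilon_J$ is not a zero divisor in
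$\cK_0\otimes_{K(x)}\cK_t$. Since $\Omega/K(x)$ is separable, this ring embeds in
the product of the rings $\cK_0\otimes_{\Omega,\sigma}\cK_t$, where $\sigma$ runs
through the $K(x)$-embeddings $\Omega\to\cK_t$. Each factor is a domain, because
$\Omega$ is algebraically closed. The image of $\xi$ in it is
\[
  \sum_Iy_I\otimes\sum_J\sigma(b_{JI})\,\varepsilon_J,\qquad
  b_{JI}=\prod_lb_{j_li_l}(x_l).
\]
The $\sigma(b_{JI})$ are integral over $K[[z]]$, as each $T(x_l)$ is a unit in
that ring. Extend the evaluation $z\mapsto0$ to a homomorphism from the integral
closure of $K[[z]]$ in $\cK_t$ to $\Qbar$. For $J$ in the support of $e$, the
function $b_{JI}$ equals $1$ if $J=I$ and $0$ otherwise. So
$\sum_J\sigma(b_{JI})\varepsilon_J$ is sent to $e_I$, and is nonzero for some
$I$. By the first step, $\xi$ has nonzero image in every factor.

Finally, suppose that $a\Phi=0$ with $a\in\cK_0^{n'}$. Then
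\[
  \xi\cdot\sum_sa_s\otimes Q\varphi_s=\sum_p(a\Phi)_p\otimes f_p=0.
\]
Thus $\sum_sa_s\otimes Q\varphi_s=0$, and $a=0$.
\end{proof}

\section{A zero estimate}\label{sec:zero}

In this section, we show that if a polynomial in $x$ and $\varepsilon$ with small
coefficients vanishes to high order at $t$, then $t$ satisfies an algebraic
relation of small size. We keep the notation of \S\ref{sub:several}.

Fix weights $h_1,\dots,h_m\ge1$, and let $h_*$ be their minimum. For a
multi-index $j$, put $|j|=\sum j_l$ and $\langle j\rangle=\sum j_lh_l$. The
\emph{index} $\ind G$ of a nonzero $G\in\Qbar[[z]]$ is the least
$\langle j\rangle$ such that $z^j$ occurs in $G$. For nonzero $P\in\Z[x]$, we put
\[
  \size P=\sum_lh_l\deg_{x_l}P+h_*\log M(P),
\]
where $M$ is the Mahler measure. The index and the size are nonnegative, and
additive on products. We recall from~\cite[\S1.6]{BG} that
\begin{equation}\label{eq:mahler}
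  1\le M(P)\le\|P\|\le2^{\sum_l\deg_{x_l}P}M(P).
\end{equation}
If $P$ is not constant, $h_P$ denotes the least weight of a variable that occurs
in~$P$.

\subsection{Resultants}

\begin{prop}\label{prop:roth}
Let $0<\gamma\le1$. Let $P_0\in\Z[x]$ be nonzero, with $P_0(t)=0$ and
$\ind P_0\ge\gamma\size P_0$. Then there is a nonzero $P\in\Z[x]$ with $P(t)=0$
and
\[
  \size P\le(48/\gamma)^{2^m}h_P.
\]
\end{prop}

\begin{proof}
We prove the bound with $m$ replaced by the number of variables that occur in
$P_0$, by induction on this number. A nonzero constant does not vanish at $t$, so
the initial case is empty.

By additivity, some irreducible factor $P$ of $P_0$ in $\Z[x]$ satisfies
$\ind P>0$ and $\ind P\ge\gamma\size P$. Write $\iota=\ind P$. If $\iota<2h_P$,
then $\size P\le2h_P/\gamma$ and we are done. Assume that $\iota\ge2h_P$. Choose a
variable $x_l$ of weight $h_P$ that occurs in $P$, let $p=\deg_{x_l}P$, and let
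$P_1$ be the resultant of $P$ and $\partial_lP$ with respect to $x_l$. It is
nonzero, and involves fewer variables than $P_0$.

The partial degrees of $P_1$ are at most $2p$ times those of $P$, and
$\|P_1\|\le(p\|P\|)^{2p}$. By~\eqref{eq:mahler}, we have
$\log(p\|P\|)\le\log M(P)+2\sum_i\deg_{x_i}P$. Hence
\[
  \size P_1\le6p\size P.
\]

To estimate the index, we compute the resultant in the variable $z_l$. The
Sylvester matrix has $2p-1$ columns, corresponding to $z_l^0,\dots,z_l^{2p-2}$.
The entries in the column of $z_l^a$ have index at least $\iota-(a+1)h_P$. The
number of columns for which this is at least $\iota/2$ is
\[
  \min\bigl(2p-1,\lfloor\iota/(2h_P)\rfloor\bigr)
  \ge\min\bigl(p,\iota/(4h_P)\bigr)\ge\gamma p/4,
\]
because $\iota\ge\gamma\size P\ge\gamma ph_P$. All other entries have nonnegative
index, so
\[
  \ind P_1\ge\frac{\gamma p\iota}{8}\ge\frac{\gamma^2}{48}\size P_1.
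\]
In particular $\ind P_1>0$. We conclude by applying the induction hypothesis to
$P_1$ and $\gamma^2/48$.
\end{proof}

\subsection{Wronskians}

Let $X=(X_J)$ be a row vector of $\mu^m$ indeterminates. Fix $N\ge1$, and let
$n_0$ be an upper bound for the number of monomials of degree $N$ in~$X$.

\begin{lem}\label{lem:wronskian}
Let $F\in\Z[x,X]$ be homogeneous of degree $N$ in $X$, with $\deg_{x_l}F\le r_l$.
Suppose that $G=F(x,\varepsilon)$ is nonzero. Then there is a nonzero
$P_0\in\Z[x]$ such that
\begin{gather*}
  \ind P_0\ge\ind G-O(1),\qquad \deg_{x_l}P_0\le[k:\Q]\,n_0r_l+O(1),\\
  \log\|P_0\|\le[k:\Q]\,n_0\log\|F\|+O(\log(2+|r|)).
\end{gather*}
The implied constants do not depend on $F$ or $r$.
\end{lem}

\begin{proof}
Extend $\partial_l$ to a derivation $\nabla_l$ of $k(x)[X]$ by setting
\[
  \nabla_lX=-X\,(1\otimes\dots\otimes A(x_l)\otimes\dots\otimes1).
\]
By~\eqref{eq:dual}, the substitution $H\mapsto H(x,XZ)$ transforms $\nabla_l$
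into $\partial_l$. We identify forms of degree $N$ in $X$ with their rows of
coefficients. The substitution is then right multiplication by a matrix
$\mathbf Z$, which is invertible over $K[[z]]$.

The $K$-span of the entries of $F\mathbf Z$ contains $G$, as we see by setting
$X=e$. Choose a basis $G_1=G,G_2,\dots,G_s$ of this span. Then $s\le n_0$, and
$F\mathbf Z=(G_1,\dots,G_s)E$ for a matrix $E$ over $K$ of rank $s$. By the
generalized Wronskian criterion for linearly independent power
series~\cite{BD}, there are multi-indices $b_1,\dots,b_s$ with $|b_i|<s$ such
that $W=\det(\partial^{b_i}G_j)$ is nonzero. Expanding along the first column
gives $\ind W\ge\ind G-O(1)$.

The matrix with rows $\nabla^{b_i}F$ equals
$(\partial^{b_i}G_j)\,E\,\mathbf Z^{-1}$. It has rank $s$, and its $s\times s$
minors are divisible by $W$ in $K[[z]]$. Multiply each row by
$\prod_lT(x_l)^{n_0}$. The entries then lie in $\cO_k[x]$ and have degree at most
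$r_l+O(1)$ in $x_l$. In every complex embedding, their norms $\|\cdot\|$ are at
most $\|F\|(2+|r|)^{O(1)}$. We take for $P_0$ the norm from $k$ to $\Q$ of a
nonzero $s\times s$ minor.
\end{proof}

\section{Relations between values at several points}\label{sec:several}

We now prove the Diophantine result on which the counting rests. From here on,
the weights are $h_l=h(t_l)$.

\begin{thm}\label{thm:several}
There is an effective $c$, depending only on $g$, such that the following holds
with $B=(2D/\kappa)^{c^m}$. Let $K\supset k$ be a number field of degree at most
$D$, and let $t_1,\dots,t_m\in K$ be $\kappa$-small points of height greater
than~$B$. Suppose that the $\nu^m$ products $g_{j_1}(t_1)\cdots g_{j_m}(t_m)$ are
linearly dependent over $K$. Then there is a nonzero $P\in\Z[x]$ with $P(t)=0$
and $\size P\le Bh_P$.
\end{thm}

\subsection{Parameters}

A product of $n$ of the one-variable series $y_j$ has the following property:
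its coefficients of $x^0,\dots,x^a$ have conjugates, and a common denominator,
bounded by $\exp(c_2n(a+1))$. With this $c_2$ and with $c_1$ from
Lemma~\ref{lem:height}, we put
\begin{gather*}
  L=\Bigl\lceil\frac{2D(2c_1+3m+3)}{\kappa}\Bigr\rceil,\qquad
  \alpha=\frac1{2DL^m},\qquad N_0=(2\mu^m/\alpha)^2,\\
  n_0=(N_0+1)^{\mu^m},\qquad C=2c_2n_0Lm,\qquad
  \gamma=\frac1{2[k:\Q]\,n_0N_0(m+C)}.
\end{gather*}
If $c$ is large enough in terms of $g$, then $B$ exceeds the heights of the
roots of $T$, and
\begin{equation}\label{eq:B}
  B\ge C,\qquad \kappa B\ge2c_2n_0+4,\qquad B\ge(48/\gamma)^{2^m}.
\end{equation}
In particular $T(t_l)\ne0$, and $t$ lies inside a polydisc on which all the $y_J$
converge. Re-expansion at $t$ is therefore an injective homomorphism from the
$K[x]$-algebra generated by the $y_J$ to $\C_v[[z]]$.

\subsection{Using the relation}

Write the given relation as $\sum_Je_Jy_J(t)=0$, and define $\varepsilon$ as in
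\S\ref{sub:several}. By~\eqref{eq:dual}, the series
$\sum_J\varepsilon_J\,y_J(t+z)$ is constant. Hence
\begin{equation}\label{eq:relation}
  \sum_J\varepsilon_J\,y_J(t+z)=0\qquad\text{in }\C_v[[z]].
\end{equation}

\begin{lem}\label{lem:eliminate}
For some $1\le N\le N_0$, there are monomials $f_1,\dots,f_n$ of degree $N$ in
$\varepsilon$, linearly independent over $K(x)$, and an integer $n'$ with
$0<(1-\alpha)n\le n'\le n\le n_0$, such that
\[
  \Psi_0(t+z)\,f_p=\sum_{q>n'}\Psi_{pq}(t+z)\,f_q\qquad(1\le p\le n').
\]
Here $\Psi_0\ne0$ and the $\Psi_{pq}$ are elements of $K[[x]]$, given by forms of
degree $n'$ in the $y_J$ with coefficients in $K[x]$.
\end{lem}

\begin{proof}
Let $H(N)$ be the dimension of the $K(x)$-span of the monomials of degree $N$ in
$\varepsilon$. We have $1\le H(N)\le(N+1)^{\mu^m}$. Moreover
\[
  \alpha N_0=2\mu^m\sqrt{N_0}>\mu^m\log(N_0+1),
\]
so that $(1-\alpha)^{-N_0}>H(N_0)$. Hence $H(N-1)\ge(1-\alpha)H(N)$ for some
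$1\le N\le N_0$.

Choose bases of monomials $\varphi_1,\dots,\varphi_{n'}$ and $f_1,\dots,f_n$ in
degrees $N-1$ and $N$, and form the matrix $\Phi$ of Lemma~\ref{lem:rank}.
Multiplying~\eqref{eq:relation} by $Q\varphi_s$ gives
$\sum_p\Phi_{sp}(t+z)f_p=0$. Since $\Phi$ has rank $n'$, we can reorder the $f_p$
so that its first $n'$ columns have a nonzero determinant $\Psi_0$. The lemma
follows from Cramer's rule.
\end{proof}

\subsection{The auxiliary polynomial}

Let $R$ be a real parameter tending to infinity. The symbols $O(\cdot)$ and
$o(\cdot)$ may depend on $K$, $t$, $e$ and all the data fixed above. By the choice
of $c_2$, the series $\Psi_0$ and $\Psi_{pq}$ satisfy the following bound,
uniformly in the multi-index $a$. Their coefficients of $x^{a'}$, for $a'\le a$
componentwise, have conjugates and a common denominator bounded by
\begin{equation}\label{eq:growth}
  \exp\bigl(c_2n_0|a|+O(1)\bigr).
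\end{equation}
The same bound then holds for their absolute values in $\C_v$.

Put $r_l=\lfloor R/h_l\rfloor$, so that $|r|\le mR/h_*$. We look for
$F_1,\dots,F_n\in\Z[x]$, not all zero, with $\deg_{x_l}F_p<r_l$, such that
\begin{equation}\label{eq:vanishing}
  \Lambda_q:=\Psi_0F_q+\sum_{p\le n'}\Psi_{pq}F_p
  \ \in\ (x_1^{Lr_1},\dots,x_m^{Lr_m})\,K[[x]]\qquad(q>n').
\end{equation}
There are $n\prod r_l$ unknowns. In an integral basis of $K$, the conditions
become at most
\[
  D\,\alpha n\,L^m\prod r_l=\tfrac12\,n\prod r_l
\]
linear equations over $\Z$. By~\eqref{eq:growth}, their coefficients are bounded
by $\exp(2c_2n_0L|r|+O(1))$. Siegel's lemma~\cite[\S2.9]{BG} gives a solution
with
\begin{equation}\label{eq:F}
  \log\sum_p\|F_p\|\le CR/h_*+o(R)\le R+o(R).
\end{equation}
Let $G=\sum_pF_pf_p\in K[[z]]$. It is nonzero, since the $f_p$ are linearly
independent over $K(x)$. By Lemma~\ref{lem:eliminate},
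\begin{equation}\label{eq:G}
  \Psi_0(t+z)\,G=\sum_{q>n'}\Lambda_q(t+z)\,f_q.
\end{equation}

\begin{lem}\label{lem:index}
For all large $R$, we have $\ind G>R/N_0$.
\end{lem}

\begin{proof}
Order multi-indices by $\langle\cdot\rangle$, breaking ties lexicographically.
Let $\omega z^j$ and $\omega_0z^{j_0}$ be the least terms of $G$ and of
$\Psi_0(t+z)$. The second does not depend on $R$. Suppose that
$\langle j\rangle\le R/N_0$ for arbitrarily large $R$. We compare two bounds for
the nonzero number $\omega\in K$.

Consider the coefficients of $z^b$ in the $f_p$, for $b\le j+j_0$ componentwise.
Each is a sum of $R^{O(1)}$ terms, and each term is a product of $N$ entries of
$e$ and $N$ coefficients of each $Z_{t_l}$. By Lemma~\ref{lem:height}, these
coefficients form a family of height at most
\begin{equation}\label{eq:f}
  Nc_1\langle j+j_0\rangle+O(\log R)\le c_1R+o(R).
\end{equation}
By~\eqref{eq:F}, the coefficients of the $F_p(t+z)$ form a family of height at
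most
\[
  R+|r|\log2+\langle r\rangle+o(R)\le3mR+o(R).
\]
Thus $h(\omega)\le(c_1+3m)R+o(R)$, and~\eqref{eq:liouville} gives
\begin{equation}\label{eq:lower}
  \log|\omega|\ge-D(c_1+3m)R+o(R).
\end{equation}

For the upper bound, write $\Lambda_q=\sum_a\Lambda_{q,a}x^a$.
By~\eqref{eq:growth} and~\eqref{eq:F}, we have
$|\Lambda_{q,a}|\le\exp(R+c_2n_0|a|+o(R))$, uniformly in $a$.
By~\eqref{eq:vanishing}, only indices with $\langle a\rangle\ge LR-O(1)$ occur.
Since $t_l$ is $\kappa$-small, \eqref{eq:B} gives
\[
  2\exp(c_2n_0)\,|t_l|\le\tfrac12\exp(-\kappa h_l/2).
\]
For $b\le j+j_0$, we also have
$|t^{-b}|\le\exp(D\langle b\rangle)\le\exp(DR+O(1))$ by~\eqref{eq:liouville}.
Bounding binomial coefficients by $2^{|a|}$, we find that the coefficient of
$z^b$ in $\Lambda_q(t+z)$ satisfies
\[
  \Bigl|\sum_a\binom ab\Lambda_{q,a}t^{a-b}\Bigr|
  \le\exp\Bigl((D+1)R-\frac{\kappa LR}2+o(R)\Bigr)\sum_a2^{-|a|}.
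\]
The coefficient of $z^{j+j_0}$ on the left of~\eqref{eq:G} is $\omega_0\omega$.
On the right, we bound the coefficients of $f_q$ by~\eqref{eq:f}
and~\eqref{eq:liouville}. This yields
\begin{equation}\label{eq:upper}
  \log|\omega|\le\Bigl(Dc_1+D+1-\frac{\kappa L}2\Bigr)R+o(R).
\end{equation}
(If $n'=n$, the right side of~\eqref{eq:G} is zero, which is already impossible.)
As $\kappa L/2\ge D(2c_1+3m+3)$, the bounds~\eqref{eq:lower}
and~\eqref{eq:upper} are incompatible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:several}]
Write $G=F(x,\varepsilon)$, where $F$ is obtained from $\sum F_pf_p$ by replacing
$\varepsilon$ with $X$ in each monomial $f_p$. Lemmas~\ref{lem:wronskian}
and~\ref{lem:index}, together with the first inequality in~\eqref{eq:F}, give a
nonzero $P_0\in\Z[x]$ such that
\[
  \ind P_0\ge R/N_0-O(1),\qquad
  \size P_0\le[k:\Q]\,n_0(m+C)R+o(R).
\]
For large $R$, we have $P_0(t)=0$ and $\ind P_0\ge\gamma\size P_0$. We conclude
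by Proposition~\ref{prop:roth} and~\eqref{eq:B}.
\end{proof}

\section{Counting exceptional points}\label{sec:count}

\subsection{Eliminating the constants}

Let $\Sigma$ be the set of points counted in Theorem~\ref{thm:main}. We view
$\theta=(\theta_1,\dots,\theta_u)$ as a row vector, which we may assume to be
nonzero, and $g(t)$ as a column vector.

\begin{lem}\label{lem:wedge}
Let $t_1,\dots,t_u\in\Sigma$, not necessarily distinct. Then the products
$g_{j_1}(t_1)\cdots g_{j_u}(t_u)$ are linearly dependent over a number field of
degree at most $[k:\Q]d^u$ that contains $k$ and the $t_l$.
\end{lem}

\begin{proof}
For each $l$, there is a $u\times\nu$ matrix $E_l$, over a field $K_l\ni t_l$ of
degree at most $d$, such that $\theta E_l\ne0$ and $\theta E_l\,g(t_l)=0$. The $u$
vectors $E_l\,g(t_l)$ lie in the hyperplane $\ker\theta$ of $\C_v^u$. Let $s$ be
minimal such that the first $s$ of them are linearly dependent. The multilinear
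map
\[
  (w_1,\dots,w_s)\longmapsto E_1w_1\wedge\dots\wedge E_sw_s
\]
is defined over the compositum $kK_1\cdots K_u$, and vanishes at
$(g(t_1),\dots,g(t_s))$. It is not identically zero: take $w_l=g(t_l)$ for $l<s$,
and $w_s$ with $\theta E_sw_s\ne0$. One of its coordinates is thus a nontrivial
relation between the products of values at $t_1,\dots,t_s$. We multiply it by
$g_1(t_{s+1})\cdots g_1(t_u)$.
\end{proof}

\subsection{Proof of the main theorem}

As in the work of Davenport and Roth~\cite{DR}, we first confine the heights to a
few intervals, and then count the points in each interval.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B$ be given by Theorem~\ref{thm:several} for $m=u$ and $D=[k:\Q]d^u$. Then
$B\le(2d/\kappa)^{c^u}$. By Lemma~\ref{lem:wedge}, every $u$-tuple of points of
$\Sigma$ of height greater than $B$ is a zero of a nonzero $P\in\Z[x]$ with
\begin{equation}\label{eq:P}
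  \sum_lh_l\deg_{x_l}P+h_*\log M(P)\le Bh_P.
\end{equation}

No such tuple satisfies $h_{l+1}>Bh_l$ for all $l<u$. Indeed, in that case
\eqref{eq:P} allows only one variable $x_l$ to occur in $P$. Then $P$ is divisible
by the minimal polynomial of $t_l$, so $\log M(P)\ge h_l=h_P$. This forces
$h_*\le B$, a contradiction.

By Northcott's theorem, $\Sigma$ has finitely many points of bounded height. Let
$a_1$ be the least height greater than $B$ of a point of $\Sigma$, let $a_2$ be
the least one greater than $Ba_1$, and so on. By the previous paragraph, this
sequence has at most $u-1$ terms. Every point of $\Sigma$ has its height in
$[0,B]$ or in one of the intervals $[a_i,Ba_i]$.

Let $\Sigma_i$ be the set of points of $\Sigma$ with height in $[a_i,Ba_i]$. For a
tuple in $\Sigma_i^u$, the inequality~\eqref{eq:P} gives
$\sum_l\deg_{x_l}P\le B^2$ and $\log M(P)\le B^2$. By~\eqref{eq:mahler}, at most
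\[
  n_1=\bigl(3\exp(2B^2)\bigr)^{(B^2+1)^u}
\]
nonzero polynomials satisfy these bounds. Their product is nonzero, vanishes on
the grid $\Sigma_i^u$, and has degree at most $B^2n_1$ in each variable.
Therefore $\#\Sigma_i\le B^2n_1$.

Finally, there are at most $d\,(2^{d+1}\exp(dB)+1)^{d+1}$ algebraic numbers of
degree at most $d$ and height at most $B$. Adding $(u-1)B^2n_1$ and increasing
$c$, we obtain the theorem.
\end{proof}

\subsection{Dependent functions}

Without the independence hypothesis, the conclusion is that relations between
values come from relations between functions.

\begin{cor}\label{cor:lift}
Let $g_1,\dots,g_\nu$ be arbitrary $G$-functions. Outside a set of at most
$\exp((2d/\kappa)^{c^u})$ points, every relation $(\beta_j)$ as in
Theorem~\ref{thm:main} at a $\kappa$-small point $t$ is a $\C_v$-linear
combination of vectors $(a_j(t))$, where the $a_j\in\Qbar((x))$ are algebraic
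functions with $\sum_ja_jg_j=0$.
\end{cor}

\begin{proof}
Reorder the functions so that $g_1,\dots,g_s$ is a basis of their span over
$\overline{\Q(x)}$, and write $g_j=\sum_{i\le s}a_{ji}g_i$. The Puiseux series
$a_{ji}$ are unique, hence Galois invariant over $\Qbar((x))$, so they are Laurent
series. By Eisenstein's theorem, they converge at every $\kappa$-small $t$ with
$h(t)>c/\kappa$. Their values generate an extension of $K$ of degree at most $c$.
The relation reads
\[
  \sum_{i\le s}\Bigl(\sum_j\beta_ja_{ji}(t)\Bigr)g_i(t)=0.
\]
We discard the points of height at most $c/\kappa$, and those counted by
Theorem~\ref{thm:main} for $g_1,\dots,g_s$ and the degree $cd$. At the remaining
points, all the inner sums vanish. Hence $(\beta_j)$ is a combination of the
specializations of the relations $g_j-\sum_ia_{ji}g_i=0$.
\end{proof}

\section{Examples}\label{sec:examples}

The first two applications below use the uniformity in $\theta$. The third uses
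the effectivity of the bound.

\subsection{The span of a set of values}

\begin{cor}
Let $f$ be a transcendental $G$-function, and let $\mathcal N$ be a finite set of
nonzero integers such that $f$ converges at $1/n$ for $n\in\mathcal N$. If
$\#\mathcal N$ is large enough in terms of $f$, then
\[
  \dim_\Q\sum_{n\in\mathcal N}\Q\,f(1/n)\gg_f\log\log\log\#\mathcal N.
\]
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $g=(1,f)$ with $d=\kappa=1$, taking for
$\theta_1,\dots,\theta_u$ the number $1$ and a basis of the span. It gives
$\#\mathcal N\le\exp(2^{c^u})$.
\end{proof}

This applies to every polylogarithm, and imposes no condition on the relative
sizes of the elements of $\mathcal N$. The same bound holds for the values
$f(p^n)\in\C_p$, with constants independent of~$p$.

\begin{remark}
Independence over $\Qbar(x)$ would not suffice in Theorem~\ref{thm:main}. The Pell
equation $n(n+1)=2s^2$ shows that $\sqrt{1+1/n}\in\Q\sqrt2$ for infinitely
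many~$n$.
\end{remark}

\subsection{Series of Ramanujan type}

Consider identities of the form
\begin{equation}\label{eq:guillera}
  \sum_{j\ge0}\frac{(1/2)_j^5}{j!^5}\,\frac{P(j)}{n^j}=\xi,
  \qquad P\in\Q[j],\quad P\ne0,\quad\deg P\le4.
\end{equation}
Guillera~\cite{Gui} found such identities for $\xi=\pi^{-2}$, with $n=-4$ and
$n=-1024$.

\begin{cor}
For every $\xi\in\C$, the number of integers $n$ with $|n|\ge2$ that occur in an
identity~\eqref{eq:guillera} is at most an effective absolute constant.
\end{cor}

\begin{proof}
Let $f=\sum_j(1/2)_j^5x^j/j!^5$ and $\vartheta=x\,d/dx$. By
Theorem~\ref{thm:main} with $\theta=(1,\xi)$, it suffices to show that
$1,f,\vartheta f,\dots,\vartheta^4f$ are linearly independent over
$\overline{\Q(x)}$.

The monodromy group of the hypergeometric equation of $f$ is irreducible, and is
generated by the companion matrices of $(X-1)^5$ and
$(X+1)^5$~\cite[\S3]{BH}. Each of these matrices has the same invariant subspaces
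as any of its positive powers. So every subgroup of finite index is irreducible.
Suppose that $\mathcal D=\sum_{i\le4}a_i\vartheta^i$ has algebraic coefficients
and that $\mathcal Df$ is algebraic. Then $\mathcal D$ kills $\sigma f-f$ for all
$\sigma$ in a subgroup of finite index. These differences span a nonzero subspace
invariant under that subgroup, hence the whole solution space, of dimension $5$.
Thus $\mathcal D=0$.
\end{proof}

\subsection{Period relations}

Consider a smooth projective family over a smooth, geometrically connected curve
$S$, defined over a number field $k\subset\C$. Let $s_0\in S(k)$, and let
$x\in k(S)$ be a local parameter at $s_0$. On a small disc around $s_0$, let
$\Pi(s)$ be the period matrix of the primitive cohomology of degree $w$, with
respect to a $k$-rational de Rham frame and a flat rational basis. Then
\[
  \Pi(s)=Y(x(s))\,\Pi(s_0),
\]
where the entries of $Y$ are $G$-functions; see~\cite[Chap.~V]{And}
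and~\cite[\S1.3]{BBU}. Let $\Gamma$ be the identity component of the Zariski
closure of the monodromy group, acting on the right.

\begin{cor}\label{cor:periods}
Fix $d$, $\delta$ and $\kappa$. Among the points $s$ of the disc such that $x(s)$
is $\kappa$-small of degree at most $d$, all but an effectively bounded number
have the following property. Every polynomial $Q$ of degree at most $\delta$, with
coefficients in a number field of degree at most $d$, that vanishes at $\Pi(s)$
also vanishes on $\Pi(s)\Gamma$.
\end{cor}

\begin{proof}
Apply Corollary~\ref{cor:lift}, with $d^2$ in place of $d$, to the monomials of
degree at most $\delta$ in the entries of $Y$. Take for the $\theta_i$ the same
monomials in the entries of $\Pi(s_0)$. Outside the exceptional set, the
polynomial $X\mapsto Q(X\Pi(s_0))$ is a combination of polynomials
$\widetilde Q(x(s),X)$, where $\widetilde Q$ has algebraic functions as
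coefficients and $\widetilde Q(x,Y(x))=0$. Continue this identity along the loops
that fix these coefficients. We obtain
\[
  \widetilde Q\bigl(x(s),\Pi(s)\,\sigma\,\Pi(s_0)^{-1}\bigr)=0
\]
for all $\sigma$ in a subgroup of finite index of the monodromy group. The Zariski
closure of that subgroup contains~$\Gamma$.
\end{proof}

Suppose now that $w$ is odd and that $\Gamma$ is the full symplectic group. The
matrices that respect the Betti and de Rham pairings up to a multiplier form an
irreducible variety $\mathcal P_s$ over $\Qbar$. The set $\Pi(s)\Gamma$ is the
fiber of the multiplier map above $(2\pi i)^w$. The multipliers on whose fiber $Q$
vanishes form a constructible set defined over $\Qbar$. At a point $s$ as in
Corollary~\ref{cor:periods}, this set contains a transcendental number, so it is
cofinite, and $Q$ vanishes on $\mathcal P_s$. In other words, the period
conjecture holds at $s$ up to degree $\delta$, in the sense
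of~\cite[\S2.2]{BBU}.

For example, take a Lefschetz pencil of hypersurfaces of odd dimension over a
number field. Its monodromy is Zariski dense in the symplectic
group~\cite[Th\'eor\`eme~5.10]{Del}. By~\cite[Theorem~1.2]{BBU}, the period
conjecture holds up to degree $\delta$ for a set of integer parameters of density
one. If the member at infinity is smooth, Corollary~\ref{cor:periods} bounds the
number of remaining integers effectively. We do not treat degenerations at $s_0$
with infinite local monodromy, which are allowed in~\cite{BBU}: there the
coefficients of a relation involve $\log x(s)$, and no longer lie in a fixed
space.

\end{document}
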